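\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,tcolorbox}
\newtcolorbox{wbox}{colback=white}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{alg}{Algorithm}

\title{Thin Flows with Resetting:\\ A Clock-Driven, Strongly Polynomial Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vickrey's fluid queueing model is a standard model of selfish traffic over time. Its equilibria are built phase by phase, and each phase is governed by a static object, a {\bf thin flow with resetting}. Thin flows are known to exist by a fixed point argument, and efficient algorithms were known for special cases. This left a basic question: {\bf can a thin flow with resetting be computed in polynomial time on every network?}

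We answer it with a {\bf combinatorial, strongly polynomial algorithm} that takes $O(n^2m^2+n^3m\log m)$ arithmetic operations on $n$ nodes and $m$ arcs. Its first stage adapts the {\bf clock} that Vazirani introduced for fair core imputations of the assignment game. It finds a solution within a factor $m$, whatever the range of the capacities. A scaling stage then makes the solution exact. We also show that thin flows are the equilibria of a {\bf linear exchange market}.
\end{abstract}

\section{Introduction}

{\bf Congestion that builds and dissolves over time} has been studied since Vickrey's bottleneck model \cite{Vic69}. In its network version, each arc has a transit time and a capacity, and flow in excess of the capacity waits in a queue. In a {\em dynamic equilibrium}, or {\em Nash flow over time}, every particle takes a route that reaches the sink as early as possible.

Koch and Skutella \cite{KS11} found the structure behind these equilibria. Consider the earliest arrival time at each node as a function of the departure time from the source. The derivatives of these functions, together with a static flow on the currently shortest paths, form a {\bf thin flow with resetting}. The resetting arcs are those that have a queue. One thin flow describes the equilibrium until a queue empties or a new arc joins a shortest path, and then the next phase begins.

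Computing a thin flow is therefore the basic step in computing an equilibrium, and its complexity was left open in this line of work \cite{KS11,CCL15,CCO22,Kai22}. We ask for an algorithm that meets two criteria:
\begin{enumerate}
\item It is {\bf exact on all networks}, for any set of resetting arcs.
\item It is {\bf strongly polynomial} and calls no solver for linear or convex programs.
\end{enumerate}

Theorem \ref{thm.main} gives such an algorithm, with running time $O(n^2m^2+n^3m\log m)$. Its only outside subroutines are maximum flow and Gaussian elimination. To our knowledge, no polynomial algorithm for general networks was previously known. Our result concerns the cost of one phase. The number of phases can be exponential \cite{CCO22}, and we do not bound it.

\subsection{How was the Clock Adapted to Thin Flows?}
\label{sec.adapt}

Vazirani \cite{Vaz24} computes the leximin core imputation of the assignment game by a primal-dual method with three ingredients:
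\begin{enumerate}
\item A {\bf clock} $\Omega$ drives all dual variables that are still moving.
\item A tight edge is acted upon when it is {\bf legitimate}, i.e., about to be violated.
\item Only the {\bf smallest responsible structure} is then frozen. Everything else stays free to move.
\end{enumerate}

We use all three, with node labels in the role of the duals. Our clock measures an {\bf amount of flow}, and it runs downwards. An unfrozen node holds the smallest label at which it could obtain $\Omega$ units along a single path. When an arc becomes legitimate, we freeze that arc and the path feeding it.

In the assignment game the clock finishes the job. Here it cannot, because the flows of different paths add up. However, the only loss is that of replacing a sum of at most $m$ terms by its largest term. The clock thus removes the dependence on the magnitudes of the input. To remove the remaining error, we need answers to three questions:
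\begin{enumerate}
\item How far apart can two approximate solutions be?
\item Which arcs can be settled for good, given an approximate solution?
\item What can be done when the labels are so close to tied that no arc can be settled?
\end{enumerate}
Section \ref{sec.comp} answers them using complementarity.

\section{Related Works}

{\bf Comparison with earlier work on thin flows:}
Koch and Skutella \cite{KS11} gave a polynomial algorithm for the case without resetting arcs. Labels then increase along the flow, and the network can be peeled apart along sparsest cuts. A resetting arc allows the label to drop, which breaks this argument. Cominetti, Correa and Larr\'e \cite{CCL15} introduced the normalized definition that we use. They proved existence by a fixed point theorem and showed that the labels are unique. The closest algorithmic work is by Kaiser \cite{Kai22}, who gave a linear complementarity formulation and a polynomial algorithm for series-parallel networks.

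{\bf Comparison with linear exchange markets:}
Garg and V\'egh \cite{GV19} gave a strongly polynomial algorithm for these markets, with a bound of $O(k^{10}\log^2k)$ for $k$ agents. Section \ref{sec.market} shows that thin flows are a special case. We have not seen this connection stated before. It gives a second proof of strongly polynomial solvability, with a far larger exponent. Our algorithm does not use it.

{\bf Other related results:}
Our scaling stage borrows from the theory of minimum cost flows. Relaxing complementarity, and then pushing and relabeling, follows Goldberg and Tarjan \cite{GT90}; Garg and Kapoor \cite{GK06} used multiplicative price steps in markets. Fixing an arc by a proximity bound is the idea of Tardos \cite{Tar85}. Our proximity bound is a quantitative form of the uniqueness of labels in \cite{CCL15}, and it resembles the entrywise perturbation bound for Markov chains \cite{OCi93}.

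\section{Definitions and Preliminary Facts}

For a node set $S$, let $\delta^+S$ and $\delta^-S$ be the sets of arcs leaving and entering $S$.

\begin{definition}
A {\bf network} is an acyclic digraph $G=(V,E)$ with a source $s$ from which every node is reachable, a sink $t\ne s$, rational capacities $\nu_e>0$ and a rational demand $d>0$. Each arc is either {\bf resetting}, with $\gamma_e=0$, or {\bf free}, with $\gamma_e=1$. Define
\[ \rho_e(a,y)=\max\{\gamma_e a,\ y/\nu_e\}. \]
\end{definition}

\begin{definition}
A {\bf thin flow with resetting} is an $s$--$t$ flow $x\ge0$ of value $d$, together with labels $\ell\in\mathbb R^V$, such that
\begin{align}
&\ell_s=1\quad\text{and}\quad \ell_w=\min_{e=vw}\rho_e(\ell_v,x_e)\ \text{ for all } w\ne s, \tag{T1}\\
&\ell_w=\rho_e(\ell_v,x_e)\ \text{ for all } e=vw \text{ with } x_e>0. \tag{T2}
\end{align}
\end{definition}

\begin{theorem}[Cominetti, Correa and Larr\'e \cite{CCL15}]
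\label{thm.exist}
Every network has a thin flow with resetting.
\end{theorem}

\begin{example}
\label{ex.basic}
Take free arcs $sa,sb,bt$ of capacity 1, a resetting arc $at$ of capacity 3, and $d=8$. The thin flow sends 6 units through $a$ and 2 units through $b$. The labels of $(s,a,b,t)$ are $(1,6,2,2)$.
\end{example}

We will also need Hoffman's theorem \cite{Sch03}: for $f\le c$, a circulation $x$ with $f\le x\le c$ exists if and only if $f(\delta^+S)\le c(\delta^-S)$ for all $S$.

\subsection{From Flows to Circulations}

Delete the nodes from which $t$ cannot be reached, and add a resetting {\bf return arc} $ts$ of capacity $d$. The result, $N_0$, is strongly connected, and each of its cycles uses the return arc. We call a network with these two properties {\bf closed}. From now on we work in closed networks. The numbers $n$ and $m$ bound the numbers of nodes and arcs, including the return arc.

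\begin{definition}
Let $\alpha\ge1$. A pair $(x,\ell)$ with $x\ge0$ and $\ell>0$ is {\bf $\alpha$-consistent} if every arc $e=vw$ satisfies
\begin{align}
&\ell_w\le\alpha\,\rho_e(\ell_v,x_e), \tag{C1}\\
&x_e>0\ \Longrightarrow\ \rho_e(\ell_v,x_e)\le\alpha\,\ell_w. \tag{C2}
\end{align}
It is {\bf $\alpha$-thin} if, in addition, $x$ is a circulation. Labels $\ell$ are $\alpha$-thin if some $x$ makes $(x,\ell)$ so. A node is {\bf used} by $x$ if it is an end of an arc with positive flow.
\end{definition}

Every $\alpha$-consistent pair satisfies, for each arc $e=vw$,
\begin{equation}
\label{eq.star}
x_e\le\alpha\nu_e\ell_w,\qquad\text{and}\qquad \ell_w>\alpha\gamma_e\ell_v\ \Longrightarrow\ x_e\ge\nu_e\ell_w/\alpha .
\end{equation}

\begin{lemma}
\label{lem.equiv}
$N_0$ has a 1-thin pair with $\ell_s=1$. Conversely, let $(x,\ell)$ be any such pair. Drop the return arc, extend $x$ by zero to $G$, and compute new labels from $x$ by (T1) in topological order. The result is a thin flow with resetting.
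\end{lemma}

\begin{proof}
Restrict the thin flow of Theorem \ref{thm.exist} to $N_0$, and put flow $d$ on the return arc. This is a circulation satisfying (C1) and (C2) with $\alpha=1$. Suppose that some labels are zero. Since $\ell_s=1$, some arc $vw$ has $\ell_v=0<\ell_w$. By (C1) it carries flow. So $v$ has positive inflow, and (C2) gives $\ell_v>0$, a contradiction.

For the converse, the return arc carries exactly $d$ by (\ref{eq.star}). Let $\bar\ell$ be the new labels. By (C1) and induction, $\bar\ell\ge\ell$ on $N_0$. A used node $w\neq s$ has an arc $e=vw$ with $x_e>0$, and $v$ is also used. By induction, $\bar\ell_w\le\rho_e(\ell_v,x_e)=\ell_w$. So $\bar\ell=\ell$ on used nodes, which gives (T2).
\end{proof}

\section{Complementarity Applied to Thin Flows}
\label{sec.comp}

This section answers the three questions of Section \ref{sec.adapt}.

\subsection{The first question: The distance between two solutions}

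Let $r>0$ be a vector on the nodes and let $\kappa\ge1$. A nonempty proper node set $S$ is {\bf $\kappa$-separated} if $\min_{v\in S}r_v>\kappa\max_{v\notin S}r_v$. Sorting the entries of $r$ shows the following: if $r_p>\kappa^{n-1}r_q$, then some $\kappa$-separated set contains $p$ but not $q$.

\begin{lemma}
\label{lem.cut}
Let $(x,\ell)$ be $\alpha$-consistent, let $(x',\ell')$ be $\beta$-thin, and put $r_v=\ell_v/\ell'_v$. Suppose that $S$ is $(\alpha\beta)^2$-separated and $x(\delta^-S)\le x(\delta^+S)$. Then $x$ and $x'$ vanish on $\delta^-S\cup\delta^+S$.
\end{lemma}

\begin{proof}
Put $a=\min_{v\in S}r_v$, $b=\max_{v\notin S}r_v$ and $\kappa=\alpha\beta$, so that $a>\kappa^2b$.

Let $e=vw$ enter $S$ with $x'_e>0$. By (C2) for $(x',\ell')$,
\[ \gamma_e\ell_v\le b\gamma_e\ell'_v\le b\beta\ell'_w<\ell_w/\alpha. \]
So (\ref{eq.star}) gives $x_e\ge\nu_e\ell_w/\alpha\ge a\nu_e\ell'_w/\alpha\ge(a/\kappa)x'_e$.

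Let $e=vw$ leave $S$ with $x_e>0$. By (C2) for $(x,\ell)$,
\[ \gamma_e\ell'_v\le\gamma_e\ell_v/a\le\alpha\ell_w/a<\ell'_w/\beta. \]
So (\ref{eq.star}) gives $x'_e\ge\nu_e\ell'_w/\beta\ge\nu_e\ell_w/(\beta b)\ge x_e/(\kappa b)$.

Write $X=x'(\delta^-S)=x'(\delta^+S)$. Summing over the arcs,
\[ (a/\kappa)X\le x(\delta^-S)\le x(\delta^+S)\le\kappa bX. \]
Since $a/\kappa>\kappa b$, we get $X=0$, and all the terms vanish.
\end{proof}

\begin{corollary}
\label{cor.prox}
Let $(x,\ell)$ be $\alpha$-thin and $(x',\ell')$ be $\beta$-thin, and put $r_v=\ell_v/\ell'_v$. If each of $p,q$ is used by $x$ or by $x'$, then $r_p\le(\alpha\beta)^{2(n-1)}r_q$.
\end{corollary}

\begin{proof}
Otherwise an $(\alpha\beta)^2$-separated set contains $p$ but not $q$. Each of $p,q$ lies on a cycle in the support of $x$ or $x'$, and both cycles pass through $s$. One of them crosses the cut, contradicting Lemma \ref{lem.cut}.
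\end{proof}

\subsection{The second question: Settling arcs}

Fix a 1-thin pair $(x^*,\ell^*)$ of $N_0$ with $\ell^*_s=1$. It is needed only in the analysis.

\begin{definition}
A closed network is {\bf faithful} if it arises from $N_0$ by deleting arcs with $x^*_e=0$, deleting isolated nodes, and declaring resetting some free arcs $vw$ with $\ell^*_w>\ell^*_v$.
\end{definition}

An arc of the last kind has $x^*_e=\nu_e\ell^*_w$. Hence $(x^*,\ell^*)$ is 1-thin in every faithful network.

\begin{definition}
\label{def.settle}
To {\bf settle} a closed network by an $\alpha$-thin pair $(x,\ell)$, put $\theta=\alpha^{2n}$ and do the following. Delete each free arc $vw$ with $\ell_v>\theta\ell_w$. Declare resetting each free arc $vw$ with $\ell_w>\theta\ell_v$. Finally, delete the nodes that lie on no $s$--$t$ path.
\end{definition}

\begin{lemma}
\label{lem.settle}
Let $N$ be faithful.
\begin{enumerate}
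\item Settling $N$ by an $\alpha$-thin pair gives a faithful network in which the pair is still $\alpha$-thin.
\item If $(x,\ell)$ is 1-thin in $N$ and $\ell_s=1$, then $(x,\ell^*)$ is 1-thin in $N_0$, with $x$ extended by zero.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $(x,\ell)$ be the pair, and let $e=vw$ be free. Suppose that $\ell_v>\theta\ell_w$. Then $x_e=0$ by (C2). If $x^*_e>0$, then $\ell^*_v\le\ell^*_w$ and both ends are used. Corollary \ref{cor.prox} then gives $\ell_v\le\alpha^{2(n-1)}\ell_w$, a contradiction. So $x^*_e=0$.

Suppose that $\ell_w>\theta\ell_v$. By (\ref{eq.star}), $x_e/\nu_e\ge\ell_w/\alpha>\ell_v$. So declaring $e$ resetting leaves $\rho_e(\ell_v,x_e)$ unchanged. Also both ends are used, and Corollary \ref{cor.prox} gives $\ell^*_w>\ell^*_v$.

Both $x$ and $x^*$ are circulations on the remaining arcs, so neither uses a node deleted in the last step.

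2. By Corollary \ref{cor.prox} applied in $N$, we have $\ell=\ell^*$ on all nodes used by $x$ or $x^*$. Let $e=vw$ be an arc of $N_0$.

If $x_e>0$, then $\rho_e(\ell^*_v,x_e)=\ell^*_w$ holds in $N$. It also holds in $N_0$, since an arc that was declared resetting has $\ell^*_v<\ell^*_w$.

If $x_e=0$, we need $\ell^*_w\le\gamma_e\ell^*_v$, with $\gamma_e$ taken from $N_0$. If this fails, then $x^*_e>0$. So $e$ belongs to $N$ and $\ell=\ell^*$ at its ends. But then (\ref{eq.star}), applied in $N$, gives $x_e>0$, a contradiction.
\end{proof}

\subsection{The third question: Ties}
\label{sec.ties}

The {\bf components} of a closed network $N$ are the connected components of its free arcs, ignoring directions. We test the guess that every free arc joins equal labels.

\begin{definition}
The {\bf tie labels} $\pi$ of $N$ are constant on each component, have $\pi_s=1$, and satisfy
\begin{equation}
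\label{eq.balance}
\sum_{e=vw\in\delta^-C}\nu_e\pi_w=\sum_{e=vw\in\delta^+C}\nu_e\pi_w\qquad\text{for every component } C.
\end{equation}
For $e=vw$ put $c_e=\nu_e\pi_w$. Put $f_e=c_e$ if $e$ is resetting, and $f_e=0$ otherwise. The {\bf misfit} $\mu(N)$ is the least $\mu\ge0$ for which some circulation satisfies $f\le x\le(1+\mu)c$.
\end{definition}

Equations (\ref{eq.balance}) are the balance equations of a continuous-time Markov chain on the components, in which an arc $e=vw$ gives a transition from $w$ to $v$ at rate $\nu_e$. The chain is irreducible because $N$ is strongly connected. So $\pi$ exists, is unique and is positive. A circulation with $f\le x\le(1+\mu)c$ makes $(x,\pi)$ a $(1+\mu)$-thin pair.

\begin{lemma}
\label{lem.estimate}
A number $\hat\mu(N)$ with $\mu(N)\le\hat\mu(N)\le m\,\mu(N)$ can be found by $m$ minimum cut computations.
\end{lemma}

\begin{proof}
Put $g(S)=f(\delta^+S)-c(\delta^-S)$. By Hoffman's theorem, $\mu=\mu(N)$ is the least nonnegative number with $g(S)\le\mu\,c(\delta^-S)$ for all $S$. For each value $\lambda$ among the $c_e$, let $D(\lambda)\geq 0$ be the maximum of $g(S)$ over the sets $S$, possibly empty, whose entering arcs all have $c_e\le\lambda$. We have
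\[ g(S)=\sum_{v\in S}\big(f(\delta^+v)-f(\delta^-v)\big)-(c-f)(\delta^-S). \]
So $D(\lambda)$ is given by a minimum cut, with infinite capacity on the arcs having $c_e>\lambda$. Put $\hat\mu=\max_\lambda D(\lambda)/\lambda$.

Every set allowed for $\lambda$ has $g(S)\le\mu m\lambda$, so $\hat\mu\le m\mu$. If $\mu>0$, take $S$ with $g(S)=\mu\,c(\delta^-S)>0$, and let $\lambda$ be the largest $c_e$ on $\delta^-S$. Then $D(\lambda)\ge\mu\lambda$.
\end{proof}

\begin{lemma}
\label{lem.ties}
Let $(x,\ell)$ be $\alpha$-thin in $N$, and let $\theta\ge\alpha^2$. Suppose that each component is connected by free arcs $vw$ with $1/\theta\le\ell_v/\ell_w\le\theta$. Then $1+\mu(N)\le\theta^n$.
\end{lemma}

\begin{proof}
Put $r_v=\ell_v/\pi_v$, and suppose that $S$ is $\theta$-separated. None of the connecting arcs crosses the cut, so $S$ is a union of components. Hence all arcs across the cut are resetting, and $c(\delta^-S)=c(\delta^+S)>0$ by (\ref{eq.balance}). By (\ref{eq.star}),
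\[ \alpha^{-1}\Big(\min_{v\in S}r_v\Big)c(\delta^-S)\le x(\delta^-S)=x(\delta^+S)\le\alpha\Big(\max_{v\notin S}r_v\Big)c(\delta^+S). \]
This contradicts $\theta\ge\alpha^2$. So no set is $\theta$-separated, and $\max r\le\theta^{n-1}\min r$. By (\ref{eq.star}) again, the circulation $\alpha x/\min r$ lies between $f$ and $\alpha^2\theta^{n-1}c\le\theta^nc$.
\end{proof}

\section{High Level Algorithmic Ideas: The Clock}

The first stage maintains a set $W\ni s$ of {\bf frozen nodes} with fixed labels $\ell_w$, and a set $H$ of {\bf frozen arcs} with both ends in $W$. The other labels follow the clock. For $\Omega\ge0$, define in topological order
\[ L_\Omega(w)=\begin{cases}\ell_w&\text{if }w\in W,\\ \min_{e=vw}\rho_e(L_\Omega(v),\Omega)&\text{if }w\notin W.\end{cases} \]
These labels are continuous and nondecreasing in $\Omega$, and they are positive when $\Omega>0$.

\begin{definition}
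An arc $e=vw\notin H$ with $w\in W$ is {\bf violated} at $\Omega$ if $\rho_e(L_\Omega(v),\Omega)<\ell_w$. It is {\bf legitimate} at $\Omega>0$ if it is violated at all smaller times, but not at $\Omega$. To obtain its {\bf ear}, start with $e$ and walk backwards along arcs that attain the minimum in $L_\Omega$, until a frozen node is reached.
\end{definition}

\begin{wbox}
\begin{alg}
\label{alg.clock}
{\bf (The Clock)}
\begin{enumerate}
\item {\bf Initialization:} $W\leftarrow\{s\}$, $\ell_s\leftarrow1$, $H\leftarrow\emptyset$, $\Omega\leftarrow d$.
\item Lower $\Omega$ to 0. {\bf Whenever} an arc is legitimate, stop the clock and do:
\begin{enumerate}
\item Add the unfrozen nodes of its ear to $W$, with labels $\ell_v\leftarrow L_\Omega(v)$.
\item Add the arcs of its ear to $H$, with time stamps $\omega_e\leftarrow\Omega$.
\end{enumerate}
\item {\bf Output:} the labels $L_0$.
\end{enumerate}
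\end{alg}
\end{wbox}

\begin{example}
In Example \ref{ex.basic}, the return arc is legitimate at $\Omega=8$. At this time the labels of $(a,b,t)$ are $(8,8,8/3)$, and the ear $s,a,t,s$ is frozen. The label of $b$ keeps falling until $bt$ becomes legitimate at $\Omega=8/3$. The output $(1,8,8/3,8/3)$ is $4/3$-thin.

It is essential to freeze only the ear. Give $at$ capacity $k>1$ and let $d=k^2$. Freezing $b$ along with the first ear would give $\ell_b=k^2$ and $\ell_t=k$. These labels are not $\alpha$-thin for any $\alpha<k$: if $b$ is used then (C2) fails on $bt$, and otherwise (C1) fails on $sb$.
\end{example}

{\bf Invariant:} The graph $(W,H)$ is strongly connected. Each $e=vw\in H$ has $\omega_e\ge\Omega$ and $\rho_e(\ell_v,\omega_e)=\ell_w$. No arc is violated at the current time $\Omega$.

\begin{lemma}
\label{lem.clock}
Algorithm \ref{alg.clock} maintains the Invariant and outputs $m$-thin labels. It takes $O(nm^2)$ operations.
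\end{lemma}

\begin{proof}
The Invariant holds initially. By continuity, an arc becomes legitimate before it becomes violated, and at that time $\rho_e(L_\Omega(v),\Omega)=\ell_w$. The other arcs of its ear satisfy this equation by choice. Adding an ear preserves strong connectivity. Freezing does not change $L_\Omega$ at the current time, and arcs into newly frozen nodes are not violated, by the definition of $L_\Omega$. So the Invariant is maintained.

Let $\ell=L_0$ be the output. Every arc $e=vw\notin H$ satisfies
\begin{equation}
\label{eq.zero}
\ell_w\le\rho_e(\ell_v,0).
\end{equation}
This holds by the Invariant if $w\in W$, and by the definition of $L_0$ otherwise. If some labels were zero, strong connectivity would give an arc $vw$ with $\ell_v=0<\ell_w$. Then $v\notin W$, so the arc is not in $H$, and this contradicts (\ref{eq.zero}). Hence $\ell>0$.

Close each ear into a cycle, using arcs frozen before it. Send around this cycle an amount equal to the time stamp of the ear, and let $x$ be the sum. There are at most $m$ ears, since each adds a new arc to $H$. A cycle through $e\in H$ belongs to the ear of $e$ or to a later one. Hence $\omega_e\le x_e\le m\omega_e$, and so $\ell_w\le\rho_e(\ell_v,x_e)\le m\ell_w$ for $e=vw\in H$. Together with (\ref{eq.zero}), this shows that $(x,\ell)$ is $m$-thin.

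It remains to find the event times. The first event is at $\Omega=d$, and it freezes the only arc into $s$. For $w\in W\setminus\{s\}$, consider the paths that end at $w$, avoid $H$, have no frozen interior node, and begin either with a resetting arc or at a frozen node $u$ with $\ell_u<\ell_w$. Let $b(w)$ be the largest bottleneck capacity of such a path, or 0 if there is none.

Some arc into $w$ is violated at $\Omega$ if and only if $\Omega<\ell_wb(w)$. Indeed, along such a path with all capacities above $\Omega/\ell_w$, every value $\rho_e(L_\Omega(v),\Omega)$ is below $\ell_w$, by induction. Conversely, starting from a violated arc, walk back along minimizing arcs until a resetting arc or a frozen node is met. This gives such a path.

So the next event is at time $\max_w\ell_wb(w)$. Each $b(w)$ is found by one pass in topological order, which gives $O(nm)$ operations per event.
\end{proof}

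\section{Remaining Ideas of the Algorithm}

\subsection{Reducing the Error}

We now improve given labels to any accuracy $\alpha>1$. The procedure keeps an $\alpha$-consistent pair and restores flow conservation. The {\bf need} of a node is its outflow minus its inflow. A node $a$ can pass need to a neighbor $b$ by one of two {\bf moves}:
\begin{enumerate}
\item {\bf Pull:} increase the flow on $e=ba$, if $\gamma_e\ell_b<\ell_a$ and $x_e<\nu_e\ell_a$. The {\bf room} of this move is $\nu_e\ell_a-x_e$.
\item {\bf Cancel:} decrease the flow on $e=ab$, if $\gamma_e\ell_a>\ell_b$ and $x_e>0$. The room is $x_e$.
\end{enumerate}
At any time, an arc offers a move to at most one of its ends.

\begin{wbox}
\begin{alg}
\label{alg.refine}
{\bf (\textsc{Refine}$(\ell',\alpha)$)}
\begin{enumerate}
\item {\bf Initialization:} $\ell\leftarrow\ell'$. For $e=vw$, set $x_e\leftarrow\nu_e\ell_w$ if $\gamma_e\ell_v<\ell_w$, and $x_e\leftarrow0$ otherwise.
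\item {\bf While} some node has positive need, walk from it along moves until the first of these cases applies:
\begin{enumerate}
\item The walk reaches a node of negative need. Pass need along the walk until a room is exhausted or the need of an end node is zero.
\item The walk closes a cycle. Pass need around the cycle until a room is exhausted.
\item The walk reaches a node $z$ with no move. {\bf Raise} $z$: set $\ell_z\leftarrow\alpha\ell_z$.
\end{enumerate}
\item {\bf Output:} $(x,\ell)$.
\end{enumerate}
\end{alg}
\end{wbox}

\begin{lemma}
\label{lem.refine}
Let $\ell'$ be $\beta$-thin, and put $K=1+2(n-1)\log(\alpha\beta)/\log\alpha$. Then Algorithm \ref{alg.refine} raises each node at most $K$ times and outputs an $\alpha$-thin pair. It takes $O(nmK)$ operations.
\end{lemma}

\begin{proof}
The initial pair is 1-consistent. After a pull on $ba$ we have $\rho_e\le\ell_a$, so (C2) holds, and (C1) is not harmed. After a cancel on $ab$, (C1) holds because $\gamma_e\ell_a>\ell_b$, and (C2) is not harmed. When $z$ has no move, each arc $bz$ has $\rho_e\ge\ell_z$, and each arc $zb$ with flow has $\gamma_e\ell_z\le\ell_b$. So raising $z$ preserves (C1) and (C2). Thus the pair is always $\alpha$-consistent, and it is $\alpha$-thin on termination.

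Needs only move towards zero, and a node of negative need is not raised. Hence $r_v=\ell_v/\ell'_v$ equals 1 at every node of negative need, and it is at least 1 elsewhere. Choose $x'$ so that $(x',\ell')$ is $\beta$-thin.

Suppose that $z$ is about to be raised and $r_z>(\alpha\beta)^{2(n-1)}$. The needs sum to zero, so some node has negative need. Hence there is an $(\alpha\beta)^2$-separated set $S\ni z$, and it contains no node of negative need. Then $x(\delta^-S)\le x(\delta^+S)$. By Lemma \ref{lem.cut}, $x$ and $x'$ vanish on the cut. It follows that all needs in $S$ are zero.

The walk to $z$ therefore starts outside $S$, and it makes a move from some $a\notin S$ to some $b\in S$. This move is not a cancel, since the cut carries no flow. So it is a pull on $e=ba$, and $\gamma_e\ell_b<\ell_a$. This gives
\[ \gamma_e\ell'_b<(r_a/r_b)\,\ell'_a<\ell'_a/\beta. \]
By (\ref{eq.star}), $x'_e>0$, a contradiction. So each node is raised at most $K$ times.

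An arc $vw$ that offers no move to its end $a$ continues to offer none until $a$ is raised. Indeed, raising the other end creates no move for $a$. The other end can change the flow only if the comparison of $\gamma_e\ell_v$ with $\ell_w$ excludes a move by $a$, and that comparison persists until $a$ is raised. Hence rooms are exhausted $O(mK)$ times, and one pointer per node finds all moves in total time $O(mK)$. Every walk ends by exhausting a room, making a need zero, or raising a node. So there are $O(mK)$ walks, each of at most $n$ steps.
\end{proof}

\subsection{Reaching an Exact Solution}

Repeated refinement alone need not end. We therefore use the tie labels either to finish, or to jump to a scale at which a component must split.

\begin{wbox}
\begin{alg}
\label{alg.main}
{\bf (Algorithm for Thin Flows with Resetting)}
\begin{enumerate}
\item {\bf Initialization:} $N\leftarrow N_0$. Let $\ell$ be the output of Algorithm \ref{alg.clock}.\\
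Set $(x,\ell)\leftarrow\textsc{Refine}(\ell,2)$ and $\varepsilon\leftarrow1$.
\item {\bf While} $\varepsilon>0$ {\bf do}:
\begin{enumerate}
\item Repeat $\lceil\log_2(8n^2m)\rceil$ times: $\varepsilon\leftarrow\varepsilon/2$ and $(x,\ell)\leftarrow\textsc{Refine}(\ell,1+\varepsilon)$.
\item Settle $N$ by $(x,\ell)$, with $\alpha=1+\varepsilon$.
\item Let $\ell$ be the tie labels of $N$, and set $\varepsilon\leftarrow\hat\mu(N)$.
\end{enumerate}
\item Find a circulation in $N$ with $f\le x\le c$.
\item {\bf Output:} $x$ as a flow in $G$, with the labels computed from it by (T1).
\end{enumerate}
\end{alg}
\end{wbox}

\section{Proof of Correctness of Algorithm \ref{alg.main}}

\begin{lemma}
\label{lem.rounds}
At the start of each iteration of Step 2, $N$ is faithful, $\ell$ is $(1+\varepsilon)$-thin in $N$, and $\varepsilon\le1$. There are at most $n$ iterations.
\end{lemma}

\begin{proof}
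The first claim holds initially by Lemmas \ref{lem.clock} and \ref{lem.refine}. Consider an iteration that starts with $N$ and $\varepsilon$. Let $\varepsilon'\le\varepsilon/(8n^2m)$ be the value after Step 2(a), and let $N'$ be the network after Step 2(b). The threshold $\theta=(1+\varepsilon')^{2n}$ satisfies
\begin{equation}
\label{eq.theta}
m(\theta^n-1)\le m\big(e^{2n^2\varepsilon'}-1\big)\le4n^2m\varepsilon'\le\varepsilon/2 .
\end{equation}
By Lemma \ref{lem.settle}, $N'$ is faithful, and the pair from Step 2(a) is $(1+\varepsilon')$-thin in both $N$ and $N'$. The two labels on each free arc of $N'$ are within a factor $\theta$. So Lemmas \ref{lem.ties} and \ref{lem.estimate}, with (\ref{eq.theta}), give $\hat\mu(N')\le\varepsilon/2\le1$. The tie labels of $N'$ are $(1+\hat\mu(N'))$-thin. This proves the first claim.

Partition the nodes of $N_0$ into the components of the current network, with deleted nodes as singletons. This partition only becomes finer. Suppose that an iteration other than the first leaves it unchanged. Then the free arcs of $N'$ connect each component of $N$. So Lemma \ref{lem.ties} applies to $N$ as well, and it gives $\hat\mu(N)\le\varepsilon/2$. But the previous iteration set $\varepsilon=\hat\mu(N)>0$, a contradiction. The partition can be strictly refined at most $n-1$ times.
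\end{proof}

\begin{theorem}
\label{thm.main}
Algorithm \ref{alg.main} computes a thin flow with resetting in strongly polynomial time. It uses $O(n^2m^2+n^3m\log m)$ arithmetic operations and comparisons.
\end{theorem}

\begin{proof}
When Step 2 ends, $N$ is faithful and $\mu(N)=0$. So the circulation of Step 3 exists, and it is 1-thin with the tie labels. By Lemma \ref{lem.settle}, $(x,\ell^*)$ is 1-thin in $N_0$. By Lemma \ref{lem.equiv}, the output is a thin flow with resetting.

The clock takes $O(nm^2)$ operations. The first call to \textsc{Refine} has $\beta=m$ and $\alpha=2$, so it takes $O(n^2m\log m)$. Every later call has $\beta\le\alpha^2$, because $1+\varepsilon\le(1+\varepsilon/2)^2$. So it has $K\le6n$ and takes $O(n^2m)$. An iteration consists of $O(\log m)$ such calls, one linear system of order at most $n$, and $m$ minimum cuts. A maximum flow and a minimum cut take $O(nm)$ operations \cite{Orl13}. Lemma \ref{lem.rounds} now gives the bound.

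Finally, all numbers have polynomial size. Each event of the clock multiplies a frozen label by one capacity and divides it by others, one for each new label. So sizes grow additively over at most $m$ events. Step 2(c) computes $\ell$ and $\varepsilon$ afresh from the input capacities, and Gaussian elimination is strongly polynomial \cite{Edm67}. Within an iteration, each label is multiplied by $O(n\log m)$ factors of the form $1+2^{-j}\varepsilon$ with $j=O(\log m)$. In a call to \textsc{Refine}, the flows are integer combinations of the numbers $\nu_e\ell'_w\alpha^k$ with $k\le K$, and they are bounded by the largest of these. These numbers have a common denominator of polynomial size.
\end{proof}

The extension procedure of \cite{KS11,CCL15} applies to a constant inflow rate when no cycle has zero transit time. For each phase it needs one thin flow, and $O(m)$ further operations to find the end of the phase. Hence we get:

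\begin{corollary}
In this setting, each phase of a dynamic equilibrium can be computed from the arrival times at its start in strongly polynomial time.
\end{corollary}

\section{Thin Flows as Market Equilibria}
\label{sec.market}

Associate a linear exchange market with $N_0$. It has one divisible good for each node and one agent for each arc. Agent $e=vw$ owns $\nu_e$ units of good $w$. Her utility is 1 per unit of $v$, $\gamma_e$ per unit of $w$, and 0 for other goods. At an equilibrium, each agent spends the value of her endowment on an optimal bundle, and all goods are exactly sold.

\begin{theorem}
\label{thm.market}
A vector $\ell>0$ is an equilibrium price vector of this market if and only if it is 1-thin. The flow $x_e$ is the money that agent $e=vw$ spends on good $v$.
\end{theorem}

\begin{proof}
Agent $e=vw$ has budget $\nu_e\ell_w$. Spending $x_e\in[0,\nu_e\ell_w]$ on $v$ and the rest on $w$ is optimal exactly when two conditions hold: $x_e=\nu_e\ell_w$ if $\ell_w>\gamma_e\ell_v$, and $x_e=0$ if $\ell_w<\gamma_e\ell_v$. Together with the range of $x_e$, these are (C1) and (C2) for $\alpha=1$.

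The money spent on good $v$ is $x(\delta^+v)+\sum_{e\in\delta^-v}(\nu_e\ell_v-x_e)$. The value of its supply is $\sum_{e\in\delta^-v}\nu_e\ell_v$. The two are equal exactly when flow is conserved at $v$.
\end{proof}

This proof works for arbitrary factors $\gamma_e\ge0$. Such factors arise when speeds vary over time \cite{PS20}, so the algorithm of \cite{GV19} applies to those thin flows too.

\section{Discussion}

The clock of \cite{Vaz24} was designed for a lexicographic objective. Thin flows have no such objective, but they acquire a greedy order once sums are replaced by maxima: large flows can be placed first, and smaller ones barely disturb them. The clock finds this order, and Lemma \ref{lem.cut} makes a crude answer good enough to refine.

We close with three open problems.
\begin{enumerate}
\item Can thin flows with spillback \cite{SV19} be computed in polynomial time? Their labels are also constrained by outgoing arcs, and our proof of Lemma \ref{lem.cut} does not cover this.
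\item Algorithm \ref{alg.clock} relies on every cycle passing through $s$. Is there a clock for arbitrary strongly connected graphs and arbitrary $\gamma_e$? It might lead to a faster strongly polynomial algorithm for all linear exchange markets.
\item Can the arrival times of a dynamic equilibrium at a given moment be computed without passing through all earlier phases?
\end{enumerate}

\end{document}
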